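\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dimH}{\dim_{\mathcal H}}

\begin{document}

\title{Intersections of planar sets under fractal families of rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Mattila says that if Borel sets $A,B\subset\R^2$ have positive Hausdorff measure in dimensions $s_A,s_B$, with $s_A+s_B>2$ and $s_B>\frac32$, then for almost every rotation $g$
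$$\dimH(A\cap(z-gB))\ge s_A+s_B-2$$
for a set of translations $z$ of positive area.

We prove this without the condition $s_B>\frac32$, and with Haar measure replaced by Hausdorff measure on any Ahlfors-David regular set of rotations, however small its positive dimension. No regularity is required of $A$ or $B$. The result follows from a sharp Kakeya theorem for lines in $\R^3$ which are observed only on a fractal set of heights. The proof is Fourier analytic and does not use the theorem of Wang and Zahl.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The basic lower bound for the dimension of the intersection of two sets in general position is due to Mattila (\cite{Mat85}; see also \cite{M95}, Chapter 13).

\begin{theorem}\label{mattila}
Let $A,B\subset\R^d$, $d\ge2$, be Borel sets with $\cH^{s_A}(A)>0$ and $\cH^{s_B}(B)>0$, where $s_A+s_B>d$ and $s_B>\frac{d+1}2$. Then for Haar almost every $g\in O(d)$,
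\begin{equation}\label{conclusion}
\mathcal L^d\left(\{z:\ \dimH(A\cap(z-gB))\ge s_A+s_B-d\}\right)>0.
\end{equation}
\end{theorem}

Mattila has conjectured that the condition $s_B>\frac{d+1}2$ is superfluous, at least if an arbitrarily small loss in the dimension is allowed. In the plane he showed that $s_A+\frac12s_B>2$ is also sufficient; see \cite{Mat23}. Pham, Shen and Tran \cite{PST} recently deduced from the Kakeya theorem of Wang and Zahl \cite{WZ} that planar sets satisfy $\dimH(A+gB)\ge\min\{s_A+s_B,2\}$ for Haar almost every $g$. They also showed that $A+gB$ has positive area for almost every $g$ when both dimensions exceed $\frac{\sqrt{13}-1}2$.

Eswarathasan, Iosevich and Taylor \cite{EIT} studied the opposite inequality for Ahlfors-David regular sets. They showed that the translation can be drawn from a fractal measure of large enough dimension, and they raised the general question of which families of transformations give intersections of the expected size (\cite{EIT}, Problem 1.3). For rotations, the question is as follows.

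\begin{problem}\label{problem}
For which measures $\theta$ on the rotation group does \eqref{conclusion} hold for $\theta$-almost every $g$, whenever $s_A+s_B>d$?
\end{problem}

The general exceptional set estimate in the plane requires the dimension of $\theta$ to exceed $4-s_A-s_B$ (see \cite{Mat23}), and so it says nothing when $s_A+s_B\le3$. In fact no lower bound smaller than one on the dimension of $\theta$ can suffice; see Remark \ref{sharp}.

When $B$ is a segment, Problem \ref{problem} is a question about orthogonal projections. Orponen and Shmerkin \cite{OS} and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} discovered that regularity can then replace size: Marstrand's dimension formula holds for every Borel set, almost everywhere with respect to any uniformly perfect measure on directions. For general $B$ the problem is of a different kind. Each pair $(a,b)\in A\times B$ determines a line in $\R^3$, and $A+gB$ is a horizontal slice of the union of these lines. We are thus led to a Kakeya problem in which the tubes are seen only on a fractal set of heights. The estimates of \cite{WZ} and \cite{GWZ} are sharp only when the observed part of a $\delta$-tube has density $\delta^{o(1)}$.

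The goals of this paper are the following.
\begin{itemize}
\item To show that in the plane every Ahlfors-David regular measure of positive dimension solves Problem \ref{problem}. The special case of Haar measure is the planar case of Mattila's conjecture.
\item To prove the underlying Kakeya theorem in $\R^3$ over a fractal set of heights, including absolute continuity and the dimension of the fibers above the critical exponent.
\end{itemize}
We make no claim about Problem \ref{problem} for $d\ge3$. The results are stated in Section \ref{mainresults} and proved in the sections that follow.

\subsection{Notation}
\begin{itemize}
\item $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$.
\item $B(x,r)$ is the ball with center $x$ and radius $r$, $|S|$ is the Lebesgue measure of $S$, and $\|\mu\|$ is the total mass of $\mu$. The image of $\mu$ under a map $\pi$ is $\pi\mu$.
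\item The \emph{spectrum} of a function is the support of its Fourier transform, normalized so that $e^{i\xi\cdot z}$ has spectrum $\{\xi\}$. For $\psi$ on $\R^2$ we put $\psi_\epsilon(z)=\epsilon^{-2}\psi(z/\epsilon)$.
\item For $t\in\R$, the map $\pi_t:\R^2\times\R^2\to\R^2$ is given by $\pi_t(x_0,x_1)=x_0+tx_1$.
\end{itemize}

\section{Main results of this paper}\label{mainresults}

\begin{definition}
A compact set $\Theta$ is Ahlfors-David regular of dimension $\alpha>0$ if it has positive diameter and $\cH^\alpha(\Theta\cap B(t,r))\approx r^\alpha$ for all $t\in\Theta$ and $0<r<\operatorname{diam}\Theta$.
\end{definition}

\subsection{Intersections of rotated sets}

\begin{theorem}\label{rotated}
Let $\Theta\subset SO(2)$ be Ahlfors-David regular of dimension $\alpha>0$. Let $A,B\subset\R^2$ be Borel sets with $\cH^{s_A}(A)>0$ and $\cH^{s_B}(B)>0$. Then the following hold for $\cH^\alpha$-almost every $g\in\Theta$.

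If $s_A+s_B\le2$, then $\dimH(A+gB)\ge s_A+s_B$.

If $s_A+s_B>2$, then
$$\mathcal L^2\left(\{z:\ \dimH(A\cap(z-gB))\ge s_A+s_B-2\}\right)>0.$$
\end{theorem}

For example, the angle of $g$ may be chosen at random from the middle-third Cantor set. Reflections are covered by reflecting $B$.

\begin{remark}\label{sharp}
Regularity of $\Theta$ cannot be weakened to a Frostman condition of any exponent $\alpha<1$. By the constructions of Kaufman and Mattila \cite{KM} (see \cite{Mat23}, Section 2), for $1<s<2$ there is a set $A$ of dimension $s$ whose projections have zero length for a set of directions of dimension $2-s$. If $B$ is a segment, then $A+gB$ has zero area for all the corresponding rotations.
\end{remark}

Together with the upper bound of \cite{EIT}, Theorem \ref{rotated} determines the dimension exactly for regular sets.

\begin{corollary}\label{adregular}
If, in addition, $A$ and $B$ are Ahlfors-David regular of dimensions $s_A,s_B$ with $s_A+s_B>2$, then for $\cH^\alpha$-almost every $g\in\Theta$ there is a set of $z$ of positive area for which the Hausdorff and Minkowski dimensions of $A\cap(z-gB)$ both equal $s_A+s_B-2$.
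\end{corollary}

\subsection{Lines observed on a fractal set of heights}

It is convenient to work with the following form of regularity.

\begin{definition}\label{regular}
A probability measure $\theta$ on $\R$ is \emph{regular} of dimension $\alpha\in(0,1]$ if $\theta(B(t,r))\lesssim r^\alpha$ for all $t,r$, and there are nested finite Borel partitions $\cD_j$, $j\ge0$, of a set of full measure such that $\operatorname{diam}I\le2^{-j}$ and $\theta(I)\gtrsim2^{-j\alpha}$ for all $I\in\cD_j$. The elements of these partitions are called \emph{cubes}.
\end{definition}

Every Ahlfors-David regular subset of the line or the circle has such partitions, by Christ's construction (\cite{Ch90}, Theorem 11) with the generations repeated and relabeled.

\begin{theorem}\label{lines}
Let $\theta$ be regular and $s>0$. Let $\mu$ be a compactly supported probability measure on $\R^2\times\R^2$ such that
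\begin{equation}\label{wolff}
\mu(S\times S')\lesssim|S|^{s/2}
\end{equation}
for every rectangle $S\subset\R^2$, of any orientation, and every translate $S'$ of $S$. Then the following hold for $\theta$-almost every $t$.

If $s\le2$, then $\pi_t\mu$ vanishes on all sets of Hausdorff dimension less than $s$.

If $s>2$, then $\pi_t\mu$ is absolutely continuous, and $\dimH(\operatorname{supp}\mu\cap\pi_t^{-1}\{z\})\ge s-2$ for $\pi_t\mu$-almost every $z$.
\end{theorem}

Condition \eqref{wolff} is a form of the convex Wolff axioms of \cite{WZ}. It cannot be replaced by a condition on balls, as the lines in a plane show. In particular, Theorem \ref{lines} is not covered by projection theorems which hold for all Borel sets.

\begin{corollary}\label{kakeya}
Let $\Theta\subset\R$ be Ahlfors-David regular of dimension $\alpha>0$. Suppose that a compact set $E\subset\R\times\R^2$ contains, for every $x_1\in[0,1]^2$, a set of the form $\{(t,x_0+tx_1):t\in\Theta\}$. Then $\dimH E\ge2+\alpha$.
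\end{corollary}

The product of $\Theta$ with a disc shows that this is sharp. The case $\Theta=[0,1]$ is the Kakeya theorem in $\R^3$ \cite{WZ}.

All of these results come from an estimate at a single frequency. Let $\Delta_\epsilon(\mu)$ be the supremum of $\mu(S\times S')/|S|$ over rectangles $S$ whose shorter side is $\epsilon$ and translates $S'$ of $S$.

\begin{theorem}\label{frequency}
Let $\theta$ be regular, and let $\psi$ be a Schwartz function on $\R^2$ with spectrum in $\{\frac12\le|\xi|\le2\}$. For every $\eta>0$ there are $c,C>0$ such that
$$\left|\iint(\psi_\epsilon*\pi_t\mu)(z)\,h(t,z)\,dz\,d\theta(t)\right|\le C\epsilon^c\|\mu\|+C\epsilon^{-\eta}\Delta_\epsilon(\mu)\iint|h|^2\,dz\,d\theta$$
for all $0<\epsilon\le1$, all finite measures $\mu$ on the unit ball of $\R^4$, and all Borel $h$ with $|h|\le1$.
\end{theorem}

\begin{remark}
Here is the idea of the proof. We must cover the lines along which an oscillating function has a large integral. Split the function according to the direction $b$ of its frequency. If many directions contribute at the same heights, two of them determine the slope of the line. Otherwise the contributions have bounded total variation, so their phases are almost exactly aligned at most scales. The phase difference of two lines is a polynomial $y_0+y_1t+y_2b+y_3tb$. Level sets of two independent polynomials of this form can only share horizontal or vertical lines, and this confines the aligned lines locally to a one-parameter family.

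Gaining a fixed factor at each scale where phases fail to align is Dolgopyat's idea \cite{Do98}, used for regular sets by Dyatlov and Jin \cite{DJ18}. Lemma \ref{coherent} is a relative of $L^2$-flattening \cite{Kh} and of the planar theorem in \cite{CSWZ}. The separation of frequencies is as in the high-low method \cite{GSW}, and the dichotomy on directions resembles the broad-narrow method \cite{BG11}. The role of planks, and their selection by maximality, come from \cite{KLT} and \cite{WZ}. No result of these papers is used.
\end{remark}

\section{Proof of Theorem \ref{rotated}}

We assume Theorem \ref{lines}. The change of variables below is that of Elekes and Sharir \cite{ES11}, and the verification of \eqref{wolff} is as in \cite{PST}.

Identify $\R^2$ with $\mathbb C$. It suffices to treat one cube of $\Theta$, and after rotating $B$ we may assume that this cube contains $1$. Write its points as $g=\frac{1+it}{1-it}$. This parametrization is bi-Lipschitz, and it carries the normalized Hausdorff measure on the cube to a regular measure $\theta$. We have
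$$(1-it)(a+gb)=\pi_t(x_0,x_1),\qquad x_0=a+b,\quad x_1=i(b-a).$$
Let $\mu_A,\mu_B$ be Frostman probability measures of exponents $s_A,s_B$ on compact subsets of $A,B$. Let $\mu$ be the image of $\mu_A\times\mu_B$ under $(a,b)\mapsto(x_0,x_1)$.

Suppose that $x_0\in S$ and $x_1\in S'$, where $S$ has sides $\epsilon\le\rho$. Then $a$ lies in a fixed ball of radius $O(\rho)$. Given $a$, the point $b$ lies in two perpendicular rectangles of width $\epsilon$, hence in a ball of radius $O(\epsilon)$. The roles of $a$ and $b$ can be reversed, so
$$\mu(S\times S')\lesssim\min\{\rho^{s_A}\epsilon^{s_B},\rho^{s_B}\epsilon^{s_A}\}\le(\epsilon\rho)^{(s_A+s_B)/2}.$$
Theorem \ref{lines} applies with $s=s_A+s_B$. The measure $\pi_t\mu$ is supported in $(1-it)(A+gB)$, and the fiber of $\operatorname{supp}\mu$ over $(1-it)z$ is bi-Lipschitz equivalent to a subset of $A\cap(z-gB)$. The theorem follows.

\subsection{Proof of Corollaries \ref{adregular} and \ref{kakeya}}

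Fix $g$, and let $N(z,\epsilon)$ be the number of $\epsilon$-balls needed to cover $A\cap(z-gB)$. Theorem 2.2 of \cite{EIT} states that $\int N(z,\epsilon)\,dz\lesssim\epsilon^{2-s_A-s_B}$ for compact Ahlfors-David regular $A,B$. By the Borel--Cantelli lemma along $\epsilon=2^{-j}$, the upper Minkowski dimension is at most $s_A+s_B-2$ for almost every $z$. This gives Corollary \ref{adregular}.

In Corollary \ref{kakeya}, compactness allows us to choose $x_0$ as a bounded Borel function of $x_1$. Lebesgue measure on $[0,1]^2$, lifted to the graph of this function, satisfies \eqref{wolff} with $s=2$. So the slice of $E$ at height $t$ has dimension two for $\cH^\alpha$-almost every $t\in\Theta$. Eilenberg's inequality (\cite{Fe69}, 2.10.25) gives $\dimH E\ge2+\alpha$.

\section{Proof of Theorem \ref{lines}}

We assume Theorem \ref{frequency}, and rescale so that $\mu$ lives on the unit ball. Let $\Phi$ be a radial Schwartz function with $\widehat\Phi=1$ on $B(0,1)$ and spectrum in $B(0,2)$, and put $\psi=\Phi-\Phi_2$. The letters $\epsilon,\rho$ denote negative powers of two.

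Suppose first that $s\le2$, so that $\Delta_\rho(\mu)\lesssim\rho^{s-2}$. Fix $0<s'<s$ and $\eta<s-s'$. Let $E_{t,\epsilon}$ be the union of the $\lfloor\epsilon^{-s'}\rfloor$ dyadic $\epsilon$-squares of largest $\pi_t\mu$-measure, with ties broken by a fixed ordering. Take a Schwartz function $\varphi\ge0$ of integral one, positive on $B(0,2)$, with spectrum in $B(0,1)$. Put $h(t,\cdot)=\varphi_\epsilon*1_{E_{t,\epsilon}}$. Then $0\le h\le1$, $h\gtrsim1$ on $E_{t,\epsilon}$, $\int h\,dz\le\epsilon^{2-s'}$ and $h=\Phi_\epsilon*h$. Write $\Phi_\epsilon=\Phi_{\rho_0}+\sum_{\epsilon\le\rho<\rho_0}\psi_\rho$ with $\rho_0\approx\epsilon^{(2-s')/4}$. We obtain
$$\int\pi_t\mu(E_{t,\epsilon})\,d\theta(t)\lesssim\rho_0^{-2}\epsilon^{2-s'}+\sum_{\epsilon\le\rho<\rho_0}\left(\rho^c+\rho^{s-2-\eta}\epsilon^{2-s'}\right)\lesssim\epsilon^{c'}$$
for some $c'>0$. Hence $\sum_\epsilon\pi_t\mu(E_{t,\epsilon})<\infty$ for almost every $t$. A set of dimension less than $s'$ can be covered by arbitrarily small dyadic squares, at most $\epsilon^{-s'}$ of which have side $\epsilon$. Such a set is therefore $\pi_t\mu$-null. Let $s'$ increase to $s$ along a sequence.

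Now suppose that $s>2$. Since the support is bounded, $\Delta_\rho(\mu)\lesssim\rho^{s/2-1}$. Let $h$ be the sign of $\psi_\rho*\pi_t\mu$ on a large fixed ball. Outside this ball the $L^1$ norm of $\psi_\rho*\pi_t\mu$ is $O(\rho)$. Theorem \ref{frequency} gives $\int\|\psi_\rho*\pi_t\mu\|_1d\theta\lesssim\rho^{c'}$. Summing over $\rho$, we see that $\pi_t\mu$ has a density $f_t$ for almost every $t$.

Fix $2<s'<s$ and $\eta<\min\{s-s',\frac s2-1\}$. For a dyadic cube $X\subset\R^4$ of side $\epsilon$, let $f_{X,t}$ be the density of $\pi_t(\mu|_X)$, chosen jointly Borel in $(t,z)$. Let $h_X(t,\cdot)$ be the indicator function of $\{f_{X,t}>\epsilon^{s'-2}\}$. Then
$$\int h_X\,dz\le\epsilon^{2-s'}\mu(X),\qquad\|\Phi_\epsilon*f_{X,t}\|_\infty\lesssim\epsilon^{s-2},\qquad\Delta_\rho(\mu|_X)\lesssim(\rho\epsilon)^{s/2-1}\quad(\rho<\epsilon).$$
It follows that
$$\iint f_{X,t}h_X\,dz\,d\theta\lesssim\Big(\epsilon^{s-s'}+\sum_{\rho<\epsilon}\big(\rho^c+\rho^{-\eta}(\rho\epsilon)^{s/2-1}\epsilon^{2-s'}\big)\Big)\mu(X)\lesssim\epsilon^{c'}\mu(X).$$
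Sum over $X$ and $\epsilon$. By the Borel--Cantelli lemma, for $\theta\times\mu$-almost every $(t,x)$ we have $f_{X,t}(\pi_tx)\le\epsilon^{s'-2}$ for all small cubes $X\ni x$. The conditional measure of $\mu$ on $\pi_t^{-1}\{z\}$ gives $X$ the mass $f_{X,t}(z)/f_t(z)$. By the mass distribution principle, almost every fiber has dimension at least $s'-2$. Letting $s'$ increase to $s$ completes the proof.

\section{Proof of Theorem \ref{frequency}}

Fix $0<\eta<10^{-3}$ and put $\beta=10\eta$. In this section, implicit constants depend only on $\theta$ and $\eta$ unless we say otherwise.

\subsection{Planks and waves}

A cube always carries its generation. For $I\in\cD_j$ put $r_I=2^{-j}$, fix $t_I\in I$, and let $\bar I=[t_I-2r_I,t_I+2r_I]$. These intervals are nested whenever the cubes are. Let $\theta_I$ be the normalized restriction of $\theta$ to $I$. For a power of two $\Lambda$, let $I[\Lambda]$ be the set of cubes $J\subset I$ with $r_J=r_I/\Lambda$. With constants depending only on $\theta$,
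\begin{equation}\label{basic}
\theta_I(J)\approx\Lambda^{-\alpha}\quad(J\in I[\Lambda]),\qquad\theta_I(B(t,\rho r_I))\lesssim\rho^\alpha.
\end{equation}
Applying the second bound in the subcubes of size comparable to $1/|w|$, we get
\begin{equation}\label{oscillate}
\theta_I\{t:|e^{iwt}-\zeta|\le\rho\}\lesssim\rho^\alpha\qquad(|w|r_I\ge1,\ \zeta\in\mathbb C).
\end{equation}

A \emph{line} is an affine map $x(t)=x_0+tx_1=(u_x(t),v_x(t))$ from $\R$ to $\R^2$. Its \emph{phase} is
$$\phi_x(t,b)=v_x(t)+b\,u_x(t).$$
A \emph{box} is a product $Q=I\times\tau$ of a cube and an interval. It defines a norm $\|x\|_Q=\sup_{\bar I\times\tau}|\phi_x|$ on the space of lines. For any $t\in\bar I$ and any $b$ in the concentric triple $3\tau$,
$$\|x\|_Q\approx|\phi_x(t,b)|+r_I|\partial_t\phi_x(t,b)|+|\tau||u_x(t)|+r_I|\tau||u_x'|.$$
A \emph{$Q$-plank} is a ball of radius one in this norm. Let $\cN_Q(Z)$ be the largest cardinality of a $1$-separated subset of $Z$. It is comparable to the number of $Q$-planks needed to cover $Z$. If $J\subset I$ and $\tau'\subset3\tau$, then with absolute constants
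\begin{equation}\label{trivial}
\cN_{I\times\tau'}(Z)\lesssim\cN_{I\times\tau}(Z)\lesssim\Big(\frac{r_I|\tau|}{r_J|\tau'|}\Big)^2\cN_{J\times\tau'}(Z).
\end{equation}
Define the \emph{content}
$$\cC_{I\times\tau}(Z)=\inf\sum_i|\tau_i|^{-1-\beta},$$
where the infimum is over all covers of $Z$ by $(I\times\tau_i)$-planks with $\tau_i\subset3\tau$.

Given $\delta>0$, a \emph{$(b,\sigma)$-wave} is a Borel function $g(t,z)=g_t(z)$ such that each $g_t$ is continuous with spectrum in
$$\{\xi\in\R^2:\ |\xi_2-1|\le\delta,\ |\xi_1/\xi_2-b|\le\sigma\}.$$
Let $R$ be large and let $\Omega$ be the set of lines with $|x_0|,|x_1|\le R$. Let $W\in[R^\gamma,2R^\gamma)$ be a power of two, where $\gamma=\gamma(\theta,\eta)>0$ is specified below.

\begin{proposition}\label{main}
For each integer $0\le n\le\lceil5/\gamma\rceil$ there are $c=c_n>0$ and $\delta=\delta_n>0$ such that the following holds for large $R$. Let $\sigma_0=W^{-n}$, $|b_0|\le n$ and $\tau_0=[b_0-2\sigma_0,b_0+2\sigma_0)$. Let $I_0$ be a cube with $r_0=r_{I_0}>1/R$. Let $g$ be a $(b_0,\sigma_0)$-wave with $|g|\le1$ and $\|g_t\|_2\le R^2$ for all $t$. Put
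$$E(I)=\int\|g_t\|_2^2\,d\theta_I(t),\qquad Z_0=\Big\{x\in\Omega:\Big|\int g(t,x(t))\,d\theta_{I_0}(t)\Big|\ge R^{-c}\Big\}.$$
Then
\begin{equation}\label{goal}
\cC_{I_0\times\tau_0}(Z_0)\le R^{300\eta}(r_0\sigma_0)^{2\beta}E(I_0).
\end{equation}
\end{proposition}

We first deduce Theorem \ref{frequency} from the case $n=0$. Here constants may also depend on $\psi$. We may assume that $\epsilon$ is small. We may also assume that $h(t,\cdot)$ is supported in a large fixed ball, at the cost of an error $O(\epsilon)\|\mu\|$. Split $\psi$ into $O(1)$ Schwartz functions with spectra of diameter much smaller than $\delta_0$. For each of them, move the convolution onto $h$, rotate the plane, and dilate it by a factor comparable to $R=2/\epsilon$. The integral to be estimated becomes a constant times $\iint g(t,x(t))\,d\theta\,d\mu(x)$. Here the rescaled $\mu$ lives on $\Omega$, and $g$ is a $(0,1)$-wave with $|g|\le1$ and $\|g_t\|_2\lesssim R\|h(t,\cdot)\|_2\lesssim R$.

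For $I_0\in\cD_0$ and $\tau\subset3\tau_0$, an $(I_0\times\tau)$-plank has measure $\lesssim\Delta_\epsilon(\mu)\epsilon^2/|\tau|$. Hence \eqref{goal} gives $\mu(Z_0)\lesssim R^{300\eta}\Delta_\epsilon(\mu)\iint|h|^2$. The lines outside $Z_0$ contribute at most $R^{-c}\|\mu\|$. Summing over $I_0\in\cD_0$ proves the theorem, with $300\eta$ in place of $\eta$.

\subsection{Proof of Proposition \ref{main}}

We argue by downward induction on $n$. The Cauchy--Schwarz inequality in frequency gives $\|g_t\|_\infty^2\lesssim\sigma_0\|g_t\|_2^2$. For $n=\lceil5/\gamma\rceil$ this is $O(R^{-1})$, and $Z_0$ is empty if $c=\frac14$. For smaller $n$ we may assume that $Z_0$ is nonempty, and then the same inequality gives
\begin{equation}\label{lowerE}
E(I_0)\gtrsim R^{-2c}/\sigma_0.
\end{equation}

\emph{Parameters.} Lemmas \ref{heavy} and \ref{coherent} provide constants $H_0,L_0,D$ and $0<c_*\le\eta$, depending only on $\theta$ and $\eta$. We put $\gamma=\eta c_*/10$ and let $\kappa_1$ be a small absolute multiple of $\alpha c_*$. Next we choose $a$ and $\kappa_2$ with
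\begin{equation}\label{parameters}
a\ge\max\Big\{\frac3{\kappa_1},\frac{13}{c_{n+1}},\frac{400}{\beta\gamma}\Big\},\qquad\kappa_2=\frac\beta{4a}.
\end{equation}
After this we choose, in order, a large power of two $L$, a large power of two $K$, a small $\delta\le\delta_{n+1}$ and a large $q$, as in Lemma \ref{thin}. Finally $c=\beta\gamma/(4qa)$, and $R$ is large in terms of all these.

\emph{Decomposition by direction.} Put $\sigma=\sigma_0/W\ge R^{-6}$, $b_k=b_0+k\sigma$ and $\tau^k=[b_k,b_k+\sigma)$ for $|k|\le W$. Let $\chi\ge0$ be smooth and supported in $[-1,1]$, with integer translates summing to one. The multipliers $\chi((\xi_1/\xi_2-b_k)/\sigma)$ give
$$g=\sum_kg^k,\qquad|g^k|\lesssim1,\qquad\sum_k\|g^k_t\|_2^2\le\|g_t\|_2^2,$$
where $g^k$ is a $(b_k,\sigma)$-wave. A \emph{sector} is a dyadic subinterval of $\tau_0$ of length at least $\sigma$. We write $b_\tau$ for the left endpoint of a sector $\tau$.

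Let $\mathfrak H$ be the Hilbert space of functions $F$ on $\R^2$ with spectrum in $[-2,2]^2$, with the norm $\|F\|^2=\int|F(z)|^2(1+|z|)^{-4}dz$. Every such $F$ is reproduced by convolution with a fixed Schwartz function. Hence $|F(0)|\lesssim\|F\|$, and differentiation is bounded on $\mathfrak H$. Define $G^k_x(t)\in\mathfrak H$ by
$$G_x^k(t)(z)=e^{-iz_2/\delta}\,g^k\big(t,\ x(t)+\sigma^{-1}z_1(1,-b_k)+\delta^{-1}z_2(0,1)\big).$$
For a box $Q=I\times\tau$, with $\tau$ a sector, put
$$V_x(Q;s,h)=\sum_{b_k\in\tau}\int_Ie^{i(st+hb_k)}G^k_x(t)\,d\theta(t),\qquad V_x(Q)=V_x(Q;0,0).$$
We measure the contribution of $Q$ to the line $x$ in two ways:
\begin{align*}
m_x(Q)&=\sup_{s,h\in\R}\frac{\|V_x(Q;s,h)\|}{1+r_I|s|+|\tau||h|},\\
n_x(Q)&=\sup_{s\in\R}\frac1{1+r_I|s|}\Big(\frac32\int\|V_x(Q;s,h/|\tau|)\|^2\frac{dh}{(1+|h|)^4}\Big)^{1/2}.
\end{align*}
The denominators decrease on passing to smaller boxes. So $m_x$ is subadditive under all partitions into boxes, and $n_x$ is subadditive under partitions of $I$ alone. With absolute constants,
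\begin{equation}\label{compare}
\|V_x(Q)\|\lesssim n_x(Q)\lesssim m_x(Q).
\end{equation}
The first inequality holds because $h\mapsto V_x(Q;0,h/|\tau|)$ has spectrum in an interval of length one. For $\tau=\tau^k$ the two quantities coincide, and we write
$$N^k_I(x)=m_x(I\times\tau^k)/\theta(I)=n_x(I\times\tau^k)/\theta(I)\lesssim1.$$

\begin{lemma}\label{heavy}
There is $H_0=H_0(\theta,\eta)$ such that, for every cube $J$, the estimate
$$\cN_{J\times\tau_0}(Z)\le R^{10\eta}\sigma_0E(J)$$
holds for $Z=\{x\in\Omega:\sum_kN^k_J(x)>H_0\}$. If $r_J\le R^{\eta-1}$, it also holds for $Z=\{x\in\Omega:\max_kN^k_J(x)\ge R^{-\eta}\}$.
\end{lemma}

\emph{Maximal boxes.} Call a cube $J$ \emph{heavy} for $x$ if $\sum_kN^k_J(x)>H_0$ or $r_J\le1/R$. By Lemma \ref{heavy}, the lines for which $I_0$ is heavy have content $\lesssim R^{70\eta}E(I_0)$, which is negligible in \eqref{goal}. We discard them.

For each remaining $x\in\Omega$, let $\mathcal S_x$ consist of the largest cubes in $I_0$ that have a heavy child. These cubes partition $I_0$, and none of them is heavy. Call $Q=I\times\tau$ \emph{admissible} for $x$ if $I\subset I_0$ is a member or an ancestor of a member of $\mathcal S_x$, and $\tau$ is a sector with $|\tau|\ge8\sigma$. In particular $r_I>1/R$. For admissible $Q$ put
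$$\nu_x(Q)=\sum_{J\in\mathcal S_x,\,J\subset I}\ \sum_{b_k\in\tau}\theta(J)N^k_J(x),\qquad\Psi_x(Q)=\frac{m_x(Q)^q}{\nu_x(Q)^{q-1}\theta(I)}\Big(\frac{|\tau_0|}{|\tau|}\Big)^{\kappa_2},$$
with $\Psi_x(Q)=0$ if $m_x(Q)=0$. The function $\nu_x$ is additive, and $m_x(Q)\le\nu_x(Q)\le H_0\theta(I)$. Therefore
\begin{equation}\label{psibound}
\Psi_x(Q)\le W^{\kappa_2}m_x(Q)/\theta(I)\le H_0W^{\kappa_2}.
\end{equation}
An admissible $Q$ is \emph{maximal} for $x$ if $\Psi_x(Q')r_{I'}^{\kappa_1}\le\Psi_x(Q)r_I^{\kappa_1}$ for all admissible $Q'=I'\times\tau'\subset Q$. The next lemma is the key point.

\begin{lemma}\label{thin}
For every sufficiently large $L$, one can choose $K,\delta,q$ so that the following holds. Let $Q=I\times\tau$ with $|\tau|\ge8K\sigma$. Let $Z_Q$ be the set of lines $x$ for which $Q$ is maximal, $m_x(Q)\ge\theta(I)/W$, and no cube $J\subset I$ with $r_J\ge R^{-\eta}r_I$ is heavy. Then to each $x\in Z_Q$ one can assign a family $\mathcal E(x)\subset I[L]$, of total $\theta_I$-measure $\lesssim L^{-\eta\alpha}$, such that
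$$\cN_Q(\{x\in Z_Q\cap P:\ I'\notin\mathcal E(x)\})\lesssim L^\beta(|\tau|/|\tau'|)^{1+\beta}$$
for every $I'\in I[L]$, every interval $\tau'\subset3\tau$ and every $(I'\times\tau')$-plank $P$.
\end{lemma}

We postpone the proofs of the two lemmas and complete the induction. Let $Z(Q,\lambda)$ be the set of lines for which $Q$ is maximal and $\Psi_x(Q)\ge\lambda$. Define
$$F(Q)=\sup_{\lambda>0}\lambda^a\,\cC_Q(Z(Q,\lambda)),\qquad U=\sum_{Q=I\times\tau}\theta_{I_0}(I)\,r_I^{-2\beta}|\tau|^{-\beta}F(Q).$$
The sum is over $I\subset I_0$ with $r_I>1/R$ and sectors with $|\tau|\ge8\sigma$. It is finite. By \eqref{parameters} and \eqref{psibound}, only levels with $\lambda^a\le H_0^aW^{\beta/4}$ matter.

Suppose that $Q$ is admissible for $x$ and $\Psi_x(Q)\ge\lambda$. Maximizing over admissible sub-boxes, we find $Q'=I'\times\tau'\subset Q$ with $x\in Z(Q',\lambda(r_I/r_{I'})^{\kappa_1})$. By \eqref{trivial}, $\cC_Q\lesssim(r_I/r_{I'})^2\cC_{Q'}$. Since $a\kappa_1\ge3$, \eqref{basic} now gives
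\begin{equation}\label{zoom}
\lambda^a\,\cC_Q(\{x:\ Q\text{ is admissible and }\Psi_x(Q)\ge\lambda\})\lesssim\sum_{Q'\subset Q}\theta_I(I')F(Q').
\end{equation}
Put $Q_0=I_0\times\tau_0$. The value of $V_x(Q_0)$ at $z=0$ is $\int_{I_0}g(t,x(t))\,d\theta$. So the remaining lines of $Z_0$ have $\Psi_x(Q_0)\ge C^{-q}R^{-cq}$, and by \eqref{zoom} their content is at most
\begin{equation}\label{root}
C^{qa}\,W^{\beta/4}\,r_0^{2\beta}\sigma_0^\beta\,U.
\end{equation}
To estimate $U$, we put each triple $(Q,\lambda,x)$ with $x\in Z(Q,\lambda)$ into the first of the following cases that applies.

\emph{Case 1: $\lambda\le R^{-10/a}$.} Since $\cC_Q(\Omega)\lesssim R^4|\tau|^{-1-\beta}$, \eqref{lowerE} shows that this case contributes at most $E(I_0)$ to $U$. In the other cases, \eqref{psibound} gives
\begin{equation}\label{level}
\sum_{b_k\in\tau}N^k_I(x)\ge m_x(Q)/\theta(I)\ge R^{-11/a}\ge1/W.
\end{equation}

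\emph{Case 2: some $J\subset I$ with $r_J\ge R^{-\eta}r_I$ is heavy for $x$.} If $r_J\le1/R$, then by \eqref{level} the second part of Lemma \ref{heavy} applies to $I$. Otherwise the first part applies to $J$. We have $\sum_JE(J)\lesssim R^\eta E(I)$ over the cubes in question. By \eqref{trivial}, these lines have $\cN_Q\le R^{14\eta}\sigma_0E(I)$, and hence $\cC_Q\le R^{75\eta}E(I)$. As $r_I^{-2\beta}|\tau|^{-\beta}\le R^{80\eta}$, this case contributes at most $R^{160\eta}E(I_0)$ to $U$.

\emph{Case 3: $|\tau|<8K\sigma$.} By \eqref{level}, $N^k_I(x)\ge\lambda_1:=R^{-12/a}$ for some $b_k\in\tau$. Since $g^k$ is bounded, there are $s,z$ with $r_I|s|+|z|\lesssim1/\lambda_1$ and
$$\Big|\int e^{ist}G^k_x(t)(z)\,d\theta_I(t)\Big|\gtrsim\lambda_1.$$
The left side is $O(1)$-Lipschitz in $(r_Is,z)$, so $(s,z)$ may be taken from a fixed set of $O(\lambda_1^{-6})$ points. For each of them we apply the induction hypothesis on $I$ to the corresponding translate of $C^{-1}e^{ist}g^k$. The planks it provides may be used in $\cC_Q$, because $[b_k-6\sigma,b_k+6\sigma]\subset3\tau$. Thus these lines have
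$$\cC_Q\lesssim R^{72/a}R^{300\eta}(r_I\sigma)^{2\beta}\sum_{b_k\in\tau}\int\|g^k_t\|_2^2\,d\theta_I.$$
There are $O(\log^2R)$ possible sizes of $Q$. By \eqref{parameters}, for large $R$ this case contributes at most $W^{\beta/2}\sigma^\beta R^{300\eta}E(I_0)$ to $U$.

\emph{Case 4: none of the above.} Then $x\in Z_Q$, and the boxes $I'\times\tau$ with $I'\in I[L]$ are admissible. H\"older's inequality and maximality give
$$\Psi_x(Q)\le\sum_{I'\in I[L]}\theta_I(I')\Psi_x(I'\times\tau),\qquad\Psi_x(I'\times\tau)\le L^{\kappa_1}\Psi_x(Q).$$
So the cubes $I'\notin\mathcal E(x)$ with $\Psi_x(I'\times\tau)\ge\lambda/2$ have total $\theta_I$-measure at least $\frac14L^{-\kappa_1}$. Average over $I'$ for the lines of a maximal separated subset, and apply Lemma \ref{thin} to each plank of a cover given by \eqref{zoom} for $I'\times\tau$. The contribution of this case to $F(Q)$ is
$$\lesssim2^aL^{\kappa_1+\beta}\sum_{Q''\subset Q,\ r_{I''}\le r_I/L}\theta_I(I'')F(Q'').$$
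Insert this in $U$ and sum first over the boxes $Q$ containing a given $Q''$. Two geometric series arise, and the result is $\lesssim2^aL^{\kappa_1-\beta}U$. This is at most $\frac12U$ if $L$ is large.

Adding the four cases, and recalling that $\sigma=\sigma_0/W$, we find
$$U\lesssim\big(R^{160\eta}+W^{-\beta/2}\sigma_0^\beta R^{300\eta}\big)E(I_0).$$
Since $\sigma_0^\beta\ge R^{-60\eta}$, the second term dominates. Substituting into \eqref{root} gives \eqref{goal} for large $R$, with a factor $W^{-\beta/4}$ to absorb the constants. It remains to prove Lemmas \ref{heavy} and \ref{thin}.

\subsection{Two lemmas on phases}

The first lemma says that near equality in the triangle inequality for two nearby lines forces their phase difference to be nearly constant. Its proof is in the appendix.

\begin{lemma}\label{align}
Let $\epsilon>0$ be small. Partition $Q=I\times\tau$ into boxes $Q_i=I_i\times\tau_i$ with $r_{I_i}\le r_I/2$ and $|\tau_i|\le|\tau|/2$, all intervals being sectors. Call $x$ \emph{aligned} if $0<\sum_im_x(Q_i)\le(1+\epsilon)m_x(Q)$. Then, with $C$ absolute:
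\begin{itemize}
\item[(a)] If $x$ is aligned, then $\|V_x(Q)\|\ge(1-C\epsilon)m_x(Q)$.
\item[(b)] If $x$ and $x+y$ are aligned, $\delta\|y\|_Q\le\epsilon$, and $\phi_y$ varies by at most $\epsilon$ on each $\bar I_i\times\tau_i$, then
$$\Big|\sum_im_x(Q_i)e^{i\phi_y(t_{I_i},b_{\tau_i})}\Big|\ge(1-C\sqrt\epsilon)\sum_im_x(Q_i).$$
\end{itemize}
Part (b) also holds with $n$ in place of $m$ throughout, for partitions with $r_{I_i}\le r_I/2$ and $\tau_i=\tau$.
\end{lemma}

Let $\epsilon_0=\epsilon_0(\theta)$ be small and let $L_0=L_0(\theta,\eta)$ be a large power of two. For a sector $\tau$ write $N_J=n_x(J\times\tau)/\theta(J)$. We say that $x$ is \emph{$\tau$-coherent at $J$} if
$$\E\sqrt{N_JN_{J'}}>(1-\epsilon_0)\,\E N_{J'},$$
where $J'\in J[L_0]$ is chosen with probability $\theta_J(J')$. Now fix a cube $I$ and $\Lambda=L_0^\ell$. Let $I_j(t)$ be the cube of $I[L_0^j]$ containing $t$. Let $T_\tau(x)$ be the set of $t\in I$ such that $x$ is $\tau$-coherent at $I_j(t)$ for all but at most $\eta\ell$ of the indices $0\le j<\ell$.

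\begin{lemma}\label{coherent}
There are $0<c_*\le\eta$ and a power of two $D$, depending only on $\theta$ and $\eta$, such that the following hold if $\delta$ is small.
\begin{itemize}
\item[(a)] Put $N^*(t)=N_{I_\ell(t)}$. For every $H>0$,
$$N_I\le\int_{T_\tau(x)}\min\{N^*,H\}\,d\theta_I+\int_{\{N^*>H\}}N^*\,d\theta_I+\sqrt{HN_I}\,\Lambda^{-c_*}.$$
\item[(b)] Fix $t\in I$, an interval $\varsigma$ with endpoints $b^1,b^2$, and a bounded set $Z$ of lines. Suppose that for each $i=1,2$ one of the following holds.
\begin{itemize}
\item There is a sector $\tau$ with $b_\tau=b^i$ and $D|\tau|\le|\varsigma|$ such that $t\in T_\tau(x)$ for all $x\in Z$.
\item The slope $\partial_t\phi_x(\cdot,b^i)$ varies by at most $1/r_I$ over $x\in Z$.
\end{itemize}
Then $\cN_{I\times\varsigma}(Z)\le\Lambda^{5\eta}\cN_{I_\ell(t)\times\varsigma}(Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $N_j=N_{I_j(t)}$, and let $\E_j$ be conditional expectation given $I_j(t)$. Subadditivity gives $N_j\le\E_jN_{j+1}$. Put
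$$Y=N_0\prod_{j<\ell}\frac{N_{j+1}}{\E_jN_{j+1}}=N_\ell\prod_{j<\ell}\frac{N_j}{\E_jN_{j+1}},$$
with $0/0=0$. Then $\int Yd\theta_I=N_I$ and $Y\le N^*$. The geometric mean of the two formulas is $Y=\sqrt{N_IN^*}\prod X_j$, where $X_j=\sqrt{N_jN_{j+1}}/\E_jN_{j+1}$. Always $\E_jX_j\le1$, and $\E_jX_j\le1-\epsilon_0$ where coherence fails. Since $\prod(X_j/\E_jX_j)$ has integral at most one, the integral of $Y$ over $\{N^*\le H\}\setminus T_\tau(x)$ is at most $\sqrt{HN_I}(1-\epsilon_0)^{\eta\ell}$. This proves (a), with $L_0^{-c_*}=(1-\epsilon_0)^\eta$.

(b) Split $Z$ into at most $2^\ell$ classes according to the set of indices $j$ at which coherence fails for one of the sectors in the hypothesis. This set has at most $2\eta\ell$ elements. Fix a class $Z'$, and write $J=I_j(t)$, $J'=I_{j+1}(t)$. By \eqref{trivial} we always have $\cN_{J\times\varsigma}(Z')\le CL_0^2\cN_{J'\times\varsigma}(Z')$. We claim that, if coherence does not fail at $j$, then $CL_0^2$ can be replaced by a constant $C$ depending only on $\theta$. The total factor is then $(2C)^\ell L_0^{4\eta\ell}\le\Lambda^{5\eta}$ for large $L_0$.

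Divide a $(J'\times\varsigma)$-plank into $O(\epsilon_0^{-2})$ parts, in each of which both slopes $\partial_t\phi_x(\cdot,b^i)$ vary by at most $\epsilon_0L_0/r_J$. Let $x,x+y\in Z'$ lie in the same part. It suffices to show that $r_J|\partial_t\phi_y(\cdot,b^i)|\le1$ for $i=1,2$, since then $\|y\|_{J\times\varsigma}\le6$. Under the second alternative this is given.

Under the first alternative, both lines are $\tau$-coherent at $J$. By the Cauchy--Schwarz inequality, coherence implies
$$\E N_{J''}\le(1-\epsilon_0)^{-2}N_J,\qquad\E\Big|\frac{N_{J''}}{\E N_{J''}}-1\Big|\le3\sqrt{\epsilon_0},$$
where $J''\in J[L_0]$ is random. On $\bar J$ we have $|\phi_y(\cdot,b^i)|\le CL_0$ and $|\tau||u_y|\le CL_0/D$. So if $D$ is large and $\delta$ is small, Lemma \ref{align}(b) for $n$ applies with $\epsilon=10\epsilon_0$. It yields
$$\Big|\int e^{i\phi_y(t',b^i)}\,d\theta_J(t')\Big|\ge1-C\sqrt{\epsilon_0}.$$
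For small $\epsilon_0$, \eqref{oscillate} forces $r_J|\partial_t\phi_y(\cdot,b^i)|\le1$.
\end{proof}

\subsection{Proof of Lemma \ref{heavy}}

We begin with the second statement. Take a subset of $Z$ that is $1$-separated for $J\times\tau_0$, and fix $t\in J$ and $k$. Since $r_JR\le R^\eta$, at most $O(R^{2\eta})$ of its lines have $x(t)$ in any translate of $\{|\zeta_1|\le1/\sigma_0,\ |\zeta_2+b_k\zeta_1|\le1\}$. Also
$$\|G^k_x(t)\|^2\approx\sigma\delta\int\frac{|g^k(t,x(t)+\zeta)|^2}{(1+\sigma|\zeta_1|+\delta|\zeta_2+b_k\zeta_1|)^4}\,d\zeta.$$
Summing over the lines gives $\sum_x\|G^k_x(t)\|^2\lesssim R^{2\eta}\sigma_0\|g^k_t\|_2^2$. Since $N^k_J(x)^2\le\int\|G^k_x(t)\|^2d\theta_J$, we conclude that
\begin{equation}\label{leaves}
\cN_{J\times\tau_0}(\{x\in\Omega:\max_kN^k_J(x)\ge R^{-\eta}\})\lesssim R^{4\eta}\sigma_0E(J)\qquad(r_J\le R^{\eta-1}).
\end{equation}

For the first statement, apply Lemma \ref{coherent} with $I=J$ and $R\le\Lambda\le L_0R$. Let $T^k(x)$ be the set of $t\in T_{\tau^k}(x)$ with $N^k_{I_\ell(t)}(x)\ge R^{-\eta}$. In part (a), take for $H$ the constant that bounds all the $N^k$. Then
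$$N_J^k(x)\lesssim\theta_J(T^k(x))+R^{-c_*}.$$
There are at most $3W\ll R^{c_*}$ indices. If $H_0$ is large, every $x\in Z$ therefore satisfies $\sum_k\theta_J(T^k(x))\ge D+1$. So the points lying in more than $D$ of the sets $T^k(x)$ have measure at least $(3W)^{-1}$. It follows that
$$\theta_J(T^k(x)\cap T^l(x))\ge(3W)^{-3}\quad\text{for some }k,l\text{ with }l-k\ge D.$$
For fixed $k,l,t$, use \eqref{trivial}, Lemma \ref{coherent}(b) with $\varsigma=[b_k,b_l]$, and \eqref{leaves}. They give
$$\cN_{J\times\tau_0}(\{x\in\Omega:t\in T^k(x)\cap T^l(x)\})\lesssim W^2R^{5\eta}R^{4\eta}\sigma_0E(I_\ell(t)).$$
Apply this to a maximal separated subset of $Z$, integrate in $t$, and sum over $k,l$. We obtain $\cN_{J\times\tau_0}(Z)\lesssim W^7R^{9\eta}\sigma_0E(J)$, which is enough because $\gamma\le\eta/10$.

\subsection{Proof of Lemma \ref{thin}}

\emph{Consequences of maximality.} Fix $x\in Z_Q$. Partition $Q$ into boxes $Q_i=I_i\times\tau_i$, with $r_{I_i}\ge R^{-\eta}r_I$ and with sectors of length $|\tau_i|\ge|\tau|/K$. All these boxes are admissible. Put
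$$p_i=\frac{m_x(Q_i)}{m_x(Q)},\qquad\rho_i=\theta_I(I_i)\Big(\frac{r_I}{r_{I_i}}\Big)^{\kappa_1}\Big(\frac{|\tau_i|}{|\tau|}\Big)^{\kappa_2},\qquad\rho=\sum_i\rho_i,\qquad\vartheta=\frac1{q-1}.$$
Maximality says that $p_i^{1+\vartheta}\rho_i^{-\vartheta}\le\nu_x(Q_i)/\nu_x(Q)$. Hence $\sum p_i^{1+\vartheta}\rho_i^{-\vartheta}\le1$. We deduce that
\begin{equation}\label{extremal}
1\le\sum_ip_i\le\rho^{1/q},\qquad\sum_{p_i\ge T\rho_i}p_i\le\frac{1+\log\rho}{\log T}\quad(T>1).
\end{equation}
The first assertion follows from subadditivity and H\"older's inequality. For the second, call the sum $p$. Then $pT^\vartheta\le1$, so $p<1$. The other terms add up to at least $1-p$, so H\"older's inequality gives
$$1\ge pT^\vartheta+(1-p)\Big(\frac{1-p}\rho\Big)^\vartheta\ge\Big(T^p\Big(\frac{1-p}\rho\Big)^{1-p}\Big)^\vartheta.$$
Taking logarithms proves the assertion. Note that it is uniform in $q$.

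Let $2\le M\le K$ be a power of two. Let $Q'$ be either $J\times\tau$ with $J\in I[M]$, or $I\times\tau''$ with $\tau''\subset\tau$ a sector of length $|\tau|/M$. Complete $Q'$ to a partition using the siblings of $J$, or of $\tau''$, and those of its ancestors. By \eqref{basic}, $\rho$ is bounded in terms of $\theta$ and $\kappa_2$, while $Q'$ has $\rho_i\lesssim M^{-\kappa_2}$. Taking $T=M^{\kappa_2/2}$ in \eqref{extremal}, we get
\begin{equation}\label{nonconc}
m_x(Q')\le\frac{C_1}{\log M}\,m_x(Q),
\end{equation}
where $C_1$ depends only on $\theta$ and $\kappa_2$. Fix a power of two $M_1$ with $3C_1/\log M_1\le\frac14$, and take $L\ge(DM_1)^4$.

\emph{The measure attached to a line.} We use the following lemma, proved in the appendix.

\begin{lemma}\label{bezout}
For all $M,C_2\ge1$ there is $\epsilon_1>0$ with the following property. Let $\omega$ be a probability measure on $[-1,1]^2$ that gives mass at most $C_2/\log(1/w)$ to every horizontal or vertical strip of width $w\in[\epsilon_1,\frac12]$. Then the set
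$$\Big\{y\in\R^3:\ |y|\le M,\ \Big|\int e^{i(y_1t+y_2b+y_3tb)}\,d\omega(t,b)\Big|\ge1-\epsilon_1\Big\}$$
lies within distance $1/M$ of a line through the origin.
\end{lemma}

Let $\epsilon_1\le1/L$ be given by this lemma for $M=L^{3/\eta}$ and for $C_2$ a large constant multiple of $1+C_1$. Let $\epsilon$ be a small absolute multiple of $\epsilon_1^2$. Choose $K\ge M/\epsilon$ and $\delta\le\epsilon/M$, and then $q$ so that $K^{2/q}\le1+\epsilon$.

Partition $Q$ into the boxes $Q_i$ whose two sides are both $K$ times smaller. Here $\rho\le K^2$, so by \eqref{extremal} every $x\in Z_Q$ is aligned. Let $\omega_x$ be the probability measure whose mass at $(t_{I_i},b_{\tau_i})$ is proportional to $m_x(Q_i)$. If the boxes $Q'$ are disjoint, and each is a union of boxes $Q_i$, then subadditivity and alignment give
\begin{equation}\label{coarse}
\omega_x\Big(\bigcup Q'\Big)\le\epsilon+\sum m_x(Q')/m_x(Q).
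\end{equation}
Use the coordinates $\tilde t=(t-t_I)/r_I$ and $\tilde b=(b-b_\tau)/|\tau|$, and write $\phi_y=y_0+y_1\tilde t+y_2\tilde b+y_3\tilde t\tilde b$. Thus $|\tau|u_y=y_2+y_3\tilde t$. By \eqref{basic}, \eqref{nonconc} and \eqref{coarse}, Lemma \ref{bezout} applies to $\omega_x$. By Lemma \ref{align}(b),
\begin{equation}\label{bohr}
\Big|\int e^{i\phi_y}d\omega_x\Big|\ge1-\epsilon_1\qquad\text{if }x,\,x+y\in Z_Q\text{ and }\|y\|_Q\le L^{2/\eta}.
\end{equation}
So for each $x\in Z_Q$ there is a unit vector $(e_2,e_3)$ such that, for all these $y$, the point $(y_2,y_3)$ lies within $1/M$ of $\R(e_2,e_3)$. Define
$$\mathcal E(x)=\{I'\in I[L]:\ |e_2+e_3\tilde t_{I'}|\le L^{-\eta}\}.$$
By \eqref{basic}, this family has measure $\lesssim L^{-\eta\alpha}$.

Now let $P$ be as in the statement. Put $G=3|\tau|/|\tau'|\ge1$ and fix $b'\in\tau'$. A difference $y$ of two lines of $P$ satisfies
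\begin{equation}\label{inplank}
|\phi_y(\cdot,b')|+G^{-1}|\tau||u_y|\lesssim\begin{cases}1&\text{on }\bar I',\\ L&\text{on }\bar I.\end{cases}
\end{equation}

\emph{Narrow planks: $G\le L^{1/\eta}$.} We may assume that $P$ contains some $x\in Z_Q$ with $I'\notin\mathcal E(x)$. We bound all of $Z_Q\cap P$. By \eqref{inplank}, \eqref{bohr} applies to any two of its lines. If $x+y\in Z_Q\cap P$, then $|y_2+y_3\tilde t_{I'}|\lesssim G$. So $(y_2,y_3)$ lies within $1/M$ of a segment of length $O(GL^\eta)$. We can therefore divide $Z_Q\cap P$ into $O(GL^{2\eta})$ classes, in each of which $(y_2,y_3)$ varies by at most $L^{-\eta}$. It suffices to show that each class has diameter $O(1)$ for $\|\cdot\|_Q$.

Let $x'$ and $x'+y$ be in one class, and put $w=\partial_t\phi_y(\cdot,b')$. By \eqref{inplank} we have $r_I|w|\lesssim L$, and we need only show that $r_I|w|\le1$. Suppose not. On $Q$, the phase $\phi_y$ differs from $wt$ plus a constant by $O(L^{-\eta})$. By \eqref{bohr}, at least half of the mass of $\omega_{x'}$ lies where $|e^{iwt}-\zeta|\lesssim L^{-\eta}$, for some fixed $\zeta$. By \eqref{oscillate}, the cubes $J\in I[L^2]$ meeting this set have total $\theta_I$-measure $\lesssim L^{-\eta\alpha}$. Apply \eqref{extremal} to the partition into the boxes $J\times\tau$, $J\in I[L^2]$, with $T=L^{\eta\alpha/2}$. Together with \eqref{coarse} it gives
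$$\frac12\le\epsilon+CL^{2\kappa_1-\eta\alpha/2}+\frac{1+2\kappa_1\log L}{\frac12\eta\alpha\log L}.$$
This is false for large $L$, because $\kappa_1\le\eta\alpha/100$.

\emph{Wide planks: $G>L^{1/\eta}$.} Again we bound all of $Z_Q\cap P$. Divide $\tau$ into $M_1$ equal sectors, and discard the at most three whose distance to $b'$ is less than $|\tau|/M_1$. Divide each of the others into $D$ equal sectors, and call the resulting sectors $\tau_l$. By Lemma \ref{align}(a), \eqref{nonconc} and \eqref{compare}, each $x\in Z_Q$ satisfies
\begin{equation}\label{far}
\sum_ln_x(I\times\tau_l)/\theta(I)\ge c'\bar m,\qquad\bar m:=m_x(Q)/\theta(I),
\end{equation}
with $c'>0$ absolute.

Choose $\Lambda=L_0^\ell\in[LG,L_0LG]$. Apply Lemma \ref{coherent}(a) to each $\tau_l$ with $H=\Lambda^{c_*}\bar m$, and sum over $l$. The third terms add up to $O(M_1\Lambda^{-c_*/2}\bar m)$, which is negligible for large $L$.

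We claim that the second terms add up to at most $\frac12c'\bar m$. If $\Lambda>R^\eta$ they vanish, because $N^*\lesssim W$ and $H\ge R^{10\gamma}/W$. If $\Lambda\le R^\eta$, apply \eqref{extremal} to the partition of $Q$ by the cubes of $I[\Lambda]$ and all sectors of length $|\tau|/(DM_1)$. Here $\rho\le DM_1\Lambda^{\kappa_1}$. By \eqref{compare}, a box on which $N^*>H$ has $p_i\ge\Lambda^{c_*/2}\rho_i$. For large $L$ such boxes have $\sum p_i\le4\kappa_1/c_*$. The claim follows from \eqref{compare}, since $\kappa_1/c_*$ is small.

Comparing with \eqref{far}, we see that each $x\in Z_Q$ has
$$\theta_I(T_{\tau_l}(x))\gtrsim M_1^{-1}\Lambda^{-\eta}\quad\text{for some }l.$$
Fix $l$ and $t$, and let $\varsigma\subset3\tau$ be the interval between $b_{\tau_l}$ and $b'$. Then $|\varsigma|\ge|\tau|/M_1=D|\tau_l|$. By \eqref{inplank}, $\cN_{I_\ell(t)\times\varsigma}(P)\lesssim L^2G$. Moreover $P$ splits into $O(L)$ parts on which $\partial_t\phi_x(\cdot,b')$ varies by at most $1/r_I$. Lemma \ref{coherent}(b) and \eqref{trivial} now give
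$$\cN_Q(\{x\in P:\ t\in T_{\tau_l}(x)\})\lesssim M_1^2\Lambda^{5\eta}L^3G.$$
Apply this to a maximal separated subset of $Z_Q\cap P$, integrate in $t$ and sum over $l$. Since $M_1^4\le L\le G^\eta$,
$$\cN_Q(Z_Q\cap P)\lesssim M_1^4\Lambda^{6\eta}L^3G\lesssim L^{6\eta}G^{1+10\eta}.$$
This completes the proof of Lemma \ref{thin}.

\section{Appendix}

\subsection{Proof of Lemma \ref{align}}

Let $\mathcal U(t,b)$ be a smooth function with values in the bounded operators on $\mathfrak H$. Suppose that $r_I^i|\tau|^j\|\partial_t^i\partial_b^j\mathcal U\|\le\epsilon$ for $i+j\le6$ on the concentric triple of $\bar I\times\tau$. After multiplying by a cutoff, expand $\mathcal U$ in a Fourier series on this triple. The coefficient of index $\mathbf j\in\mathbb Z^2$ has norm $O(\epsilon(1+|\mathbf j|)^{-6})$. The corresponding exponential is $e^{i(st+hb)}$ with $r_I|s|+|\tau||h|\lesssim|\mathbf j|$. By the definition of $m_x$,
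\begin{equation}\label{multiplier}
\Big\|\sum_{b_k\in\tau}\int_I\mathcal U(t,b_k)G^k_x(t)\,d\theta(t)\Big\|\le C\epsilon\,m_x(Q).
\end{equation}

(a) Write $m=m_x(Q)$ and $m_i=m_x(Q_i)$. Choose $s,h$ with $\|V_x(Q;s,h)\|\ge(1-\epsilon)(1+d)m$, where $d=r_I|s|+|\tau||h|$. Summing over the $Q_i$ shows that the same norm is at most $(1+\epsilon)(1+d/2)m$. Hence $d\le C\epsilon$. Now apply \eqref{multiplier} to $\mathcal U=e^{is(t-t_I)+ih(b-b_\tau)}-1$.

(b) Let $e=V_x(Q)/\|V_x(Q)\|$. Since $\|V_x(Q_i)\|\le m_i$,
$$\|V_x(Q_i)-m_ie\|^2\le2m_i\big(m_i-\operatorname{Re}\langle V_x(Q_i),e\rangle\big).$$
By (a), the expressions in parentheses add up to at most $C\epsilon m$. The Cauchy--Schwarz inequality gives $\sum_i\|V_x(Q_i)-m_ie\|\le C\sqrt\epsilon\,m$.

Because $y(t)=u_y(t)(1,-b)+\phi_y(t,b)(0,1)$ for every $b$, we have the exact identity
$$G^k_{x+y}(t)=\mathcal U_y(t,b_k)G^k_x(t),\qquad\mathcal U_y=\exp\big(i\phi_y+\sigma u_y\partial_{z_1}+\delta\phi_y\partial_{z_2}\big).$$
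Put $\phi_i=\phi_y(t_{I_i},b_{\tau_i})$. Recall that $u_y=\partial_b\phi_y$ and $\sigma\le|\tau_i|$. The functions $\phi_y-\phi_i$, $\sigma u_y$ and $\delta\phi_y$ are affine in each variable and are $O(\epsilon)$ on $\bar I_i\times\tau_i$. So they and their rescaled derivatives are $O(\epsilon)$ on the triple. As differentiation is bounded on $\mathfrak H$, \eqref{multiplier} applies on $Q_i$ to $\mathcal U_y-e^{i\phi_i}$. Consequently
$$\sum_i\|V_{x+y}(Q_i)-m_ie^{i\phi_i}e\|\le C\sqrt\epsilon\,m.$$
On the other hand, (a) for the line $x+y$ gives
$$\Big\|\sum_iV_{x+y}(Q_i)\Big\|\ge(1-C\epsilon)\sum_i\|V_{x+y}(Q_i)\|.$$
These two inequalities imply (b).

For $n$, replace $V_x(Q;s,0)$ by the function $h\mapsto V_x(Q;s,h/|\tau|)$, regarded as an element of the Hilbert space $L^2(\frac32(1+|h|)^{-4}dh;\mathfrak H)$. Multiplication by $e^{ih'b/|\tau|}$ becomes translation by $h'$, which has norm at most $(1+|h'|)^2$. The term of index $\mathbf j$ in the Fourier series now contributes $O(\epsilon(1+|\mathbf j|)^{-3})n_x(Q)$, which is still summable. So \eqref{multiplier} holds in this space with $n_x$ in place of $m_x$. The rest of the proof is unchanged, with $d=r_I|s|$.

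\subsection{Proof of Lemma \ref{bezout}}

Suppose that the conclusion fails along a sequence $\epsilon_1\to0$. Pass to a subsequence along which the measures converge weakly to a measure $\omega$, and the sets in the statement converge in the Hausdorff metric. Then $\omega$ vanishes on every horizontal or vertical line. The limit set is not contained in a line through the origin, so it contains two linearly independent vectors $y,y'$.

For each of these vectors the integral in the statement, taken against $\omega$, has modulus one. So the two polynomials $y_1t+y_2b+y_3tb$ and $y_1't+y_2'b+y_3'tb$ are constant modulo $2\pi$ almost everywhere. They are therefore both constant on some set $X$ with $\omega(X)>0$. We obtain a two-dimensional space of polynomials in the span of $1,t,b,tb$, all vanishing on $X$.

Some nonzero element of this space has no $tb$ term. Hence $X$ is contained in a line. This line is neither horizontal nor vertical, and $X$ is infinite. Every polynomial in the space thus vanishes on the whole line. Substituting the equation of the line and examining the coefficient of $t^2$, we see that no polynomial in the space has a $tb$ term. They are then all multiples of the equation of the line, which is a contradiction.

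\end{document}
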